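\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pc}{\mathcal{PC}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Julia sets of positive area with a Herman rotation number]
{Quadratic Julia sets of positive area with a Herman rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37F50, Secondary: 37F25, 37F10}

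\begin{abstract}
We show that Herman's arithmetic condition on $\alpha$ does not force the Julia set of
$P_\alpha(z)=e^{2\pi i\alpha}z+z^2$ to have zero area. In our examples the Siegel disk is bounded
by a Jordan curve through the critical point, and the area of the Julia set takes any prescribed
value in an interval. In particular, a Jordan curve on which a quadratic polynomial is conjugate
to an irrational rotation can attract a subset of the Julia set of positive area.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the area of the Julia set $J_\alpha$ of the quadratic polynomial
\[P_\alpha(z)=e^{2\pi i\alpha}z+z^2,\]
for those irrational $\alpha=[0;a_1,a_2,\dots]$ for which $P_\alpha$ has a \textit{Siegel disk}
$\Delta_\alpha$ centered at $0$. By the theorems of Siegel, Brjuno and Yoccoz, these are the
\textit{Brjuno numbers}, see \cite{Yo95}.

When $\alpha$ is well behaved, the boundary of $\Delta_\alpha$ is a Jordan curve through the
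critical point, and $J_\alpha$ has zero area. For $\alpha$ of bounded type, the first statement is
due to Douady, Ghys, Herman and \'Swi\c{a}tek \cite{Do87}, and the second to Petersen \cite{Pe96}.
Petersen and Zakeri \cite{PZ04} extended both to the numbers with $\log a_n=O(\sqrt n)$, which form
a set of full measure. Neither the arithmetic nor the method of \cite{PZ04} marks a natural
threshold, and one would like to know how far the two statements remain valid.

For the first statement the threshold is now understood in a large class of rotation numbers.
An irrational number belongs to the \textit{Herman class} $\cH$ if every analytic circle
diffeomorphism with that rotation number is analytically conjugate to a rotation. This class
contains the Diophantine numbers and is strictly contained in the Brjuno class \cite{Yo02}.
Herman proved that the critical point lies on $\partial\Delta_\alpha$ when $\alpha\in\cH$
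\cite{He85}. Let
\[\HT_N=\{[0;a_1,a_2,\dots]\in\mathbb R\setminus\mathbb Q \mid a_n\geq N \text{ for all } n\geq1\}\]
be the set of numbers of \textit{high type}, with $N$ large, and let $\cS_N$ consist of its elements
of bounded type. Using the renormalization of Inou and Shishikura \cite{IS06}, Cheraghi
\cite{Ch17} and Shishikura and Yang \cite{SY16} proved that for Brjuno $\alpha\in\HT_N$ the boundary
of $\Delta_\alpha$ is a Jordan curve, which contains the critical point exactly when
$\alpha\in\cH$.

The second statement fails for some Brjuno numbers, by the work of Buff and Ch\'eritat
\cite{BC12}. Their construction fixes the conformal radius of the limiting Siegel disk in advance,
and does not place the critical point on its boundary. Arithmetic conditions for positive area are
studied by Qiao and Qu \cite{QQ26}, and Avila and Lyubich \cite{AL22} found infinitely
renormalizable examples of a different nature. To our knowledge, it has remained open whether
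$J_\alpha$ has zero area for every $\alpha\in\cH$, that is, whether the two statements have the same
threshold. We show that they do not. Below, $K_\alpha$ denotes the filled Julia set.

\begin{mainthm}\label{T:main}
There is $N\geq2$ with the following property. Let $\beta\in\cS_N$, let
$0\leq a<\area(K_\beta)$, and let $\eps>0$. Then there is a Herman number $\alpha\in\HT_N$ with
$|\alpha-\beta|<\eps$ such that
\[\area(J_\alpha)=a,\]
and $\Delta_\alpha$ has conformal radius less than $\eps$ at $0$.
\end{mainthm}

Thus every sufficiently small positive number is the area of a quadratic Julia set. The Julia set
can also take up almost all of the filled Julia set.

\begin{maincor}\label{C:almost-all}
For every $\eps>0$ there is $\alpha\in\cH$ with $\area(J_\alpha)>(1-\eps)\area(K_\alpha)$.
\end{maincor}

Avila and Cheraghi \cite{AC18} proved that for $\alpha$ of high type, $P_\alpha$ is uniquely ergodic
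on its postcritical set, so that a Julia set of positive area carries a physical measure.
Theorem~\ref{T:main} shows that this happens even when the postcritical set has the same
topological dynamics as in the bounded type case.

\begin{maincor}\label{C:attractor}
There is $\alpha\in\cH$ with $\area(J_\alpha)>0$ for which the postcritical set is the Jordan curve
$\partial\Delta_\alpha$. For almost every $z\in J_\alpha$, the $\omega$-limit set of $z$ is this
whole curve, and the orbit of $z$ is equidistributed with respect to the harmonic measure of
$\Delta_\alpha$ viewed from $0$.
\end{maincor}

The difficulty in Theorem~\ref{T:main} is that its two demands pull in opposite directions.
For $\alpha$ to be a Herman number, the Siegel disk must reach the critical point. Its preimage
then touches the postcritical set, exactly where typical orbits in the Julia set keep returning,
and threatens to absorb them.

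The way out bears a resemblance to the main idea of \cite{AC18}. There, the postcritical set is covered by
the sectors of a deep level of the renormalization tower. A few of these sectors reach the critical
point, but most of them stay close to the Siegel disk, and time averages only see the majority.
Here there is a similar contrast between what the attractor reaches and what it weighs, with area in the
place of time. We perturb a bounded type Siegel disk so that its outer part is squeezed onto the
postcritical set of a nearby map of high type. That part still reaches the critical point, but it
has very small area. We then show that it may be followed to within any fixed distance of the
critical point while its whole basin keeps a very small area. This is Proposition~\ref{P:thin},
and it is the new step.

Three deep results enter as quoted statements: the perturbation theorem of \cite{BC12}, the
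injectivity of $P_\alpha$ on its postcritical set \cite{AC18}, and the zero area of that set
\cite{Ch13}. The criterion of \cite{Ch17,SY16} is used at the end to recognize a Herman number.
The scheme of successive approximations of the rotation number follows \cite{ABC04,BC12}.
Our rotation numbers are not explicit. We do not decide whether a Diophantine number can give a
Julia set of positive area, and we do not address the local connectivity of our examples.

Section~\ref{S:prelim} collects the quoted results, and Section~\ref{S:orbits} contains three
elementary lemmas. Section~\ref{S:thin} is devoted to Proposition~\ref{P:thin}. The results above
are derived from it in Section~\ref{S:area}.

\section{Siegel disks of high type}\label{S:prelim}

\subsection{Invariant subdisks}\label{SS:subdisks}
For $\alpha\in\mathbb R$, the critical point of $P_\alpha$ is $c_\alpha=-e^{2\pi i\alpha}/2$, and
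the involution
\[\sigma_\alpha(z)=2c_\alpha-z\]
exchanges the two preimages of each point. The \textit{postcritical set} $\pc_\alpha$ is the closure
of $\{P_\alpha^{n}(c_\alpha)\mid n\geq1\}$. We write $B(x,t)$ for the open disk of center $x$ and
radius $t$. Since $|P_\alpha(z)|>|z|$ for $|z|>2$, all filled Julia sets lie in
$\overline{B(0,2)}$.

When $P_\alpha$ is linearizable at $0$, let $r(\alpha)$ be the conformal radius of $\Delta_\alpha$,
and let $\varphi_\alpha:B(0,r(\alpha))\to\Delta_\alpha$ be the conformal isomorphism with
$\varphi_\alpha(0)=0$ and $\varphi_\alpha'(0)=1$. It conjugates the rotation
$w\mapsto e^{2\pi i\alpha}w$ to $P_\alpha$. Otherwise we set $r(\alpha)=0$.
For $0<\rho\leq r(\alpha)$ define
\begin{gather*}
\Delta_\alpha(\rho)=\varphi_\alpha(B(0,\rho)),\\
L_\alpha(\rho)=\{z\in K_\alpha\mid P_\alpha^n(z)\notin\Delta_\alpha(\rho)\text{ for all }n\geq0\},
\qquad \ell(\alpha,\rho)=\area L_\alpha(\rho).
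\end{gather*}
The set $L_\alpha(\rho)$ is compact, contains $J_\alpha$, and decreases as $\rho$ increases.

We shall use the following classical facts, valid whenever $r(\alpha)>0$; see \cite{Mi06}.
The critical point lies in $J_\alpha$, and hence $\pc_\alpha\subset J_\alpha$. The preimage of
$\Delta_\alpha$ is the disjoint union of $\Delta_\alpha$ and $\sigma_\alpha(\Delta_\alpha)$.
Every interior point of $K_\alpha$ is eventually mapped into $\Delta_\alpha$, by Sullivan's theorem
and because a quadratic polynomial has at most one non-repelling cycle in the plane. Consequently,
\begin{equation}\label{E:J}
J_\alpha=\bigcap_{0<\rho<r(\alpha)}L_\alpha(\rho).
\end{equation}

\subsection{Bounded type rotation numbers and their perturbations}

\begin{thm}[\cite{Do87}, \cite{Pe96}]\label{T:bounded}
If $\alpha$ is of bounded type, then $\Delta_\alpha$ is a Jordan domain,
$c_\alpha\in\partial\Delta_\alpha$, and $\area(J_\alpha)=0$.
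\end{thm}

Whenever $\Delta_\alpha$ is a Jordan domain, $\varphi_\alpha$ extends to a homeomorphism between the
closures, so that $P_\alpha$ is conjugate to an irrational rotation on $\partial\Delta_\alpha$.
If in addition $c_\alpha\in\partial\Delta_\alpha$, it follows that
\begin{equation}\label{E:pc-boundary}
\pc_\alpha=\partial\Delta_\alpha .
\end{equation}

The next theorem is the proposition on which the linearizable case of \cite{BC12} rests. It is
stated there for a suitable set of bounded type numbers, which its proof takes to be $\cS_N$ for
any sufficiently large $N$. It says that the Siegel disk can be shrunk with almost no loss in the
area of the points that avoid a given subdisk.

\begin{thm}[Buff--Ch\'eritat {\cite[Section 2]{BC12}}]\label{T:BC}
Let $N$ be large enough. For every $\alpha\in\cS_N$, all $0<\rho<\rho'<r(\alpha)$, and every
$\eps>0$, there is $\alpha'\in\cS_N$ such that
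\[|\alpha'-\alpha|<\eps,\qquad \rho<r(\alpha')<(1+\eps)\rho',\qquad
\ell(\alpha',\rho)\geq(1-\eps)\,\ell(\alpha,\rho).\]
\end{thm}

\subsection{The postcritical set}
The following properties come from near parabolic renormalization. Some of the references use a
modified continued fraction, for which the class of high type numbers is larger than ours.

\begin{thm}\label{T:high-type}
Let $N$ be large enough, and let $\alpha\in\HT_N$ satisfy $r(\alpha)>0$. Then:
\begin{itemize}
\item[(a)] $P_\alpha$ is injective on $\pc_\alpha$ \textup{(Avila--Cheraghi
\cite[Section 4]{AC18})};
\item[(b)] $\area(\pc_\alpha)=0$ \textup{(Cheraghi \cite{Ch13})};
\item[(c)] $\Delta_\alpha$ is a Jordan domain, and $c_\alpha\in\partial\Delta_\alpha$ if and only if
$\alpha\in\cH$ \textup{(Cheraghi \cite{Ch17}, Shishikura--Yang \cite{SY16})}.
\end{itemize}
\end{thm}

Part (b) has recently been extended to all rotation numbers by Lim \cite{Li26}.

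From now on we fix $N\geq2$ for which Theorems~\ref{T:BC} and \ref{T:high-type} hold, and we write
$\cS=\cS_N$. Each partial quotient is locally constant near an irrational number. Hence
\begin{equation}\label{E:closed}
\text{every irrational limit of elements of $\cS$ belongs to $\HT_N$.}
\end{equation}

\section{Orbits near the attractor}\label{S:orbits}

For a uniformly bounded sequence of sets $E_j\subset\mathbb C$, let $\limsup E_j$ be the compact set
of all limits of convergent sequences $z_{j_k}\in E_{j_k}$ with $j_k\to\infty$. Every neighborhood
of $\limsup E_j$ contains $E_j$ for large $j$. For measurable $E_j$, it follows that
\begin{equation}\label{E:usc}
\limsup_{j\to\infty}\area(E_j)\leq\area(\limsup E_j).
\end{equation}

\subsection{Dependence on the rotation number and on the radius}

\begin{lem}\label{L:limits}
Suppose that $\alpha_j\to\alpha$ and that $r(\alpha_j)\geq\rho>0$ for all $j$. Then:
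\begin{itemize}
\item[(a)] $\alpha$ is irrational, $r(\alpha)\geq\rho$, and $\varphi_{\alpha_j}\to\varphi_\alpha$
locally uniformly on $B(0,\rho)$;
\item[(b)] every compact subset of $\Delta_\alpha(\rho)$ is contained in $\Delta_{\alpha_j}(\rho)$
for large $j$;
\item[(c)] $\limsup_{j\to\infty}\ell(\alpha_j,\rho)\leq\ell(\alpha,\rho)$.
\end{itemize}
\end{lem}

\begin{proof}
The maps $\varphi_{\alpha_j}$ are univalent on $B(0,\rho)$ and normalized at $0$, so they form a
normal family. Any limit $\varphi$ is univalent, is normalized in the same way, and satisfies
$P_\alpha(\varphi(w))=\varphi(e^{2\pi i\alpha}w)$. If $\alpha$ were rational, an iterate of
$P_\alpha$ would be the identity, which is absurd. The image of $\varphi$ is a bounded invariant
domain containing $0$, and so lies in $\Delta_\alpha$. By Schwarz's lemma, $r(\alpha)\geq\rho$.
The normalized linearizing germ is unique, and hence $\varphi=\varphi_\alpha$ on $B(0,\rho)$.
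This proves (a), and (b) follows from Hurwitz's theorem.

Let $z\notin L_\alpha(\rho)$. Some iterate $P_\alpha^n(z)$ lies either outside $\overline{B(0,2)}$
or in $\Delta_\alpha(\rho)$. By (b), for all $z'$ near $z$ and all large $j$, the point
$P_{\alpha_j}^n(z')$ lies outside $\overline{B(0,2)}$ or in $\Delta_{\alpha_j}(\rho)$.
Thus $\limsup L_{\alpha_j}(\rho)\subset L_\alpha(\rho)$, and (c) follows from \eqref{E:usc}.
\end{proof}

Part (a) shows in particular that the function $r$ is upper semicontinuous on $\mathbb R$.

\begin{lem}\label{L:radius}
Let $\alpha\in\cS$. The function $\rho\mapsto\ell(\alpha,\rho)$ is continuous and non-increasing on
$(0,r(\alpha))$. It tends to $\area(K_\alpha)$ as $\rho\to0$, and to $0$ as $\rho\to r(\alpha)$.
\end{lem}

\begin{proof}
For $z$ in the interior of $K_\alpha$, put $t(z)=|\varphi_\alpha^{-1}(P_\alpha^n(z))|$, where $n$ is
any integer with $P_\alpha^n(z)\in\Delta_\alpha$. This does not depend on $n$, and
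$L_\alpha(\rho)=J_\alpha\cup\{t\geq\rho\}$. Each level set of $t$ is the union of the iterated
preimages of an analytic curve or of the point $0$, and so has zero area. The lemma follows, since
$\area(J_\alpha)=0$ by Theorem~\ref{T:bounded}.
\end{proof}

\subsection{Pulling back small sets}
The next lemma is the classical convergence of the Poincar\'e series at exponent two, in a form
that is uniform along a sequence of maps.

\begin{lem}\label{L:pullback}
Let $\gamma_j\to\gamma$ be real numbers, and let $X\subset J_\gamma$ be a compact set disjoint from
$\limsup\pc_{\gamma_j}$. There are a neighborhood $X'$ of $X$ and a constant $C$ such that, for all
large $j$ and every measurable $W\subset X'$,
\[\area\Big(\bigcup_{n\geq0}P_{\gamma_j}^{-n}(W)\Big)\leq C\area(W).\]
\end{lem}

\begin{proof}
Choose $\eta\in(0,1)$ such that, for large $j$, the set $\pc_{\gamma_j}$ is at distance more than
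$\eta$ from $X$. By compactness, it suffices to prove the estimate for $W\subset B(x,\eta/2)$,
where $x\in X$ is fixed.

Let $G_\theta$ be the Green's function of $K_\theta$. It is jointly continuous in $(\theta,z)$ and
satisfies $G_\theta\circ P_\theta=2G_\theta$. As $x\in J_\gamma$, there is a closed disk
$D\subset B(x,\eta/2)$ with
\[0<\max_D G_\gamma<2\min_D G_\gamma .\]
The same inequalities hold for $G_{\gamma_j}$ when $j$ is large. The sets $P_{\gamma_j}^{-n}(D)$,
$n\geq0$, are then pairwise disjoint. They all lie in $B(0,3)$, because $D$ does.

The disk $B(x,\eta)$ contains no critical value of any iterate of $P_{\gamma_j}$. So every inverse
branch $g$ of every iterate is univalent on it. By the Koebe distortion theorem, there is an
absolute constant $C_0$ with
\[\area g(W)\leq C_0\,\frac{\area(W)}{\area(D)}\,\area g(D).\]
The sets $g(D)$ are pairwise disjoint as $g$ runs over all these branches. Summing over $g$, we
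obtain the estimate with the constant $9\pi C_0/\area(D)$.
\end{proof}

\section{Geometry of perturbed Siegel disks and the area of their basins}\label{S:thin}

\subsection{Long subdisks with small basins}
For a fixed $\alpha\in\cS$, the subdisk $\Delta_\alpha(\rho)$ approaches the critical point only as
$\rho\to r(\alpha)$, and then $\ell(\alpha,\rho)\to0$. Our goal in this section is to show that a
small change of $\alpha$ removes this conflict.

\begin{propo}\label{P:thin}
Let $\alpha\in\cS$, $0<\rho<r(\alpha)$ and $\eps>0$. There are $\alpha'\in\cS$ and a radius $\rho'$
such that:
\begin{itemize}
\item[(a)] $|\alpha'-\alpha|<\eps$ and $\rho\leq\rho'<r(\alpha')<\rho+\eps$;
\item[(b)] $\dist\big(c_{\alpha'},\Delta_{\alpha'}(\rho')\big)\leq\eps$;
\item[(c)] $\ell(\alpha',\rho')\geq\ell(\alpha,\rho)-2\eps$.
\end{itemize}
\end{propo}

We first build an auxiliary sequence $\gamma_j\in\cS$ whose conformal radii tend to $\rho$. We then
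show that the outer parts of the disks $\Delta_{\gamma_j}$ collapse onto the postcritical set of the
limiting map. The number $\alpha'$ will be one of the $\gamma_j$; their limit is only a tool.
The data $\alpha$, $\rho$ and $\eps$ are fixed for the rest of the section.

\subsection{An auxiliary limit}

\begin{lem}\label{L:sequence}
There is a sequence $\gamma_j\in\cS$, converging to some $\gamma\in\HT_N$, such that:
\begin{itemize}
\item[(a)] for all $j$, $|\gamma_j-\alpha|<\eps$, $r(\gamma_j)>\rho$, and
$\ell(\gamma_j,\rho)\geq\ell(\alpha,\rho)-\eps$;
\item[(b)] $r(\gamma_j)\to\rho$ and $r(\gamma)=\rho$;
\item[(c)] $\limsup\pc_{\gamma_j}\subset\pc_\gamma$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\gamma_0=\alpha$ and $V_{-1}=[\alpha-\eps/2,\alpha+\eps/2]$. Suppose that $\gamma_j\in\cS$ has
been chosen in the interior of $V_{j-1}$, with $r(\gamma_j)>\rho$. Choose a closed interval
$V_j\subset V_{j-1}$ of length less than $2^{-j}$, containing $\gamma_j$ in its interior, such that
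for every $\theta\in V_j$:
\begin{itemize}
\item[(i)] $r(\theta)<r(\gamma_j)+2^{-j}$;
\item[(ii)] every point of $\pc_{\gamma_j}$ is within distance $2^{-j}$ of $\pc_\theta$.
\end{itemize}
Condition (i) can be met because $r$ is upper semicontinuous. For (ii), note that a finite piece of
the critical orbit of $P_{\gamma_j}$ is $2^{-j-1}$-dense in $\pc_{\gamma_j}$, and that this piece
moves continuously with the parameter.

Apply Theorem~\ref{T:BC} to $\gamma_j$, to $\rho$, and to a radius $\rho'$ slightly larger than
$\rho$, with a sufficiently small error. We obtain $\gamma_{j+1}\in\cS$ in the interior of $V_j$
with
\[\rho<r(\gamma_{j+1})<\rho+2^{-j},\qquad
\ell(\gamma_{j+1},\rho)\geq\ell(\gamma_j,\rho)-2^{-j-1}\eps .\]
This defines the sequence, and proves (a) and the first half of (b).

The $\gamma_j$ converge to the common point $\gamma$ of the intervals $V_j$. By
Lemma~\ref{L:limits}, $\gamma$ is irrational and $r(\gamma)\geq\rho$, so $\gamma\in\HT_N$ by
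\eqref{E:closed}. Taking $\theta=\gamma$ in (i) and letting $j\to\infty$ gives $r(\gamma)\leq\rho$.
Taking $\theta=\gamma$ in (ii) gives (c).
\end{proof}

\subsection{Collapse of the outer parts}

\begin{lem}\label{L:collapse}
For the sequence of Lemma~\ref{L:sequence},
\[\limsup\big(\Delta_{\gamma_j}\setminus\Delta_{\gamma_j}(\rho)\big)\subset\pc_\gamma .\]
\end{lem}

\begin{proof}
Let $x$ belong to the left hand side. After passing to a subsequence, there are points
$x_j\in\Delta_{\gamma_j}\setminus\Delta_{\gamma_j}(\rho)$ converging to $x$. Since $r(\gamma)=\rho$,
we have $\Delta_\gamma=\Delta_\gamma(\rho)$. Lemma~\ref{L:limits}(b) therefore shows that
$x\notin\Delta_\gamma$.

Assume that $x\notin\pc_\gamma$, and let $B$ be a closed disk centered at $x$ and disjoint from
$\pc_\gamma$. By \eqref{E:pc-boundary} and Lemma~\ref{L:sequence}(c), the disk $B$ avoids
$\partial\Delta_{\gamma_j}$ for large $j$. It also contains $x_j$, so that
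$B\subset\Delta_{\gamma_j}$. All the iterates of $P_{\gamma_j}$ are then bounded by $2$ on $B$.
Letting $j\to\infty$, we find that $B\subset K_\gamma$.

Thus $x$ is an interior point of $K_\gamma$ outside $\Delta_\gamma$, and there is $k\geq0$ with
$y=P_\gamma^k(x)\in\sigma_\gamma(\Delta_\gamma)$. For large $j$, the points
$y_j=P_{\gamma_j}^k(x)$ belong to $\Delta_{\gamma_j}$, and they converge to $y$. The points
$\sigma_{\gamma_j}(y_j)$ converge to $\sigma_\gamma(y)\in\Delta_\gamma$. By
Lemma~\ref{L:limits}(b), they also belong to $\Delta_{\gamma_j}$ for large $j$. This is impossible,
because $\Delta_{\gamma_j}$ and $\sigma_{\gamma_j}(\Delta_{\gamma_j})$ are disjoint.
\end{proof}

\subsection{Proof of Proposition~\ref{P:thin}}
Let $\gamma_j\to\gamma$ be as in Lemma~\ref{L:sequence}. Discarding finitely many terms, we may
assume that $r(\gamma_j)<\rho+\eps$ for all $j$. If
$\dist(c_{\gamma_j},\Delta_{\gamma_j}(\rho))\leq\eps$ for some $j$, then $\alpha'=\gamma_j$ and
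$\rho'=\rho$ have the required properties. So assume that this distance exceeds $\eps$ for all $j$.

The function $t\mapsto\dist(c_{\gamma_j},\Delta_{\gamma_j}(t))$ is continuous on
$(0,r(\gamma_j))$. It tends to $0$ as $t\to r(\gamma_j)$, by Theorem~\ref{T:bounded}. Hence there is
$t_j\in(\rho,r(\gamma_j))$ with
\begin{equation}\label{E:reach}
\dist\big(c_{\gamma_j},\Delta_{\gamma_j}(t_j)\big)=\eps .
\end{equation}
Consider the invariant annulus and its other preimage,
\[A_j=\Delta_{\gamma_j}(t_j)\setminus\Delta_{\gamma_j}(\rho),\qquad W_j=\sigma_{\gamma_j}(A_j).\]
They have the same area, and $P_{\gamma_j}^{-1}(A_j)=A_j\cup W_j$. An orbit that starts outside
$A_j$ can only enter $A_j$ through $W_j$. Therefore,
\begin{equation}\label{E:basin}
L_{\gamma_j}(\rho)\setminus L_{\gamma_j}(t_j)\subset A_j\cup\bigcup_{n\geq0}P_{\gamma_j}^{-n}(W_j).
\end{equation}
We shall show that the area of the right hand side tends to $0$.

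By Lemma~\ref{L:collapse} and \eqref{E:reach}, $\limsup A_j$ is contained in
$\pc_\gamma\setminus B(c_\gamma,\eps)$. Consequently,
\[\limsup W_j\subset X,\qquad\text{where }
X=\sigma_\gamma\big(\pc_\gamma\setminus B(c_\gamma,\eps)\big).\]
The compact set $X$ has the following three properties.

First, $X\subset J_\gamma$, because $\pc_\gamma\subset J_\gamma$ and $J_\gamma$ is invariant under
$\sigma_\gamma$.

Second, $X$ is disjoint from $\pc_\gamma$. Indeed, let $x\in X\cap\pc_\gamma$. Then $x\neq c_\gamma$,
so $x$ and $\sigma_\gamma(x)$ are distinct points of $\pc_\gamma$ with the same image. This
contradicts Theorem~\ref{T:high-type}(a). By Lemma~\ref{L:sequence}(c), $X$ is also disjoint from
$\limsup\pc_{\gamma_j}$.

Third, $\area(X)=0$ by Theorem~\ref{T:high-type}(b). Hence $\area(W_j)\to0$, by \eqref{E:usc}.

The first two properties allow us to apply Lemma~\ref{L:pullback} to $X$. For large $j$, the set
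$W_j$ lies in the neighborhood $X'$ given by that lemma, and \eqref{E:basin} yields
\[\ell(\gamma_j,\rho)-\ell(\gamma_j,t_j)\leq(1+C)\area(W_j).\]
By the third property, the right hand side is less than $\eps$ for large $j$. For such a $j$, put
$\alpha'=\gamma_j$ and $\rho'=t_j$. Then (a) and (c) follow from Lemma~\ref{L:sequence}(a), and (b)
is \eqref{E:reach}. \qed

\begin{rem}
The constant $C$ depends on $\eps$, and we have no control over it as $\eps\to0$. This does no harm,
because $j$ is chosen after $\eps$. It is also the reason for stopping at distance $\eps$ from the
critical point: the basin of the whole of $\Delta_{\gamma_j}\setminus\Delta_{\gamma_j}(\rho)$ has
area $\ell(\gamma_j,\rho)$, which need not be small.
\end{rem}

\section{Area of the Julia set}\label{S:area}

\subsection{Prescribing the area}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:radius}, there is $0<\rho_0<\min\{r(\beta),\eps/2\}$ with $\ell(\beta,\rho_0)>a$.
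Put $\alpha_0=\beta$ and $U_0=[\beta-\eps/2,\beta+\eps/2]$. We shall define, for $k\geq1$, numbers
$\alpha_k\in\cS$, radii $\rho_k$, and closed intervals $U_k\subset U_{k-1}$ of length less than
$2^{-k}$ containing $\alpha_k$ in their interiors, such that:
\begin{itemize}
\item[(1)] $\rho_{k-1}\leq\rho_k<r(\alpha_k)<\eps/2$;
\item[(2)] $\ell(\alpha_k,\rho_k)>a$;
\item[(3)] for every $\theta\in U_k$ with $r(\theta)\geq\rho_k$,
\[\ell(\theta,\rho_k)<a+2^{-k}\qquad\text{and}\qquad
\dist\big(c_\theta,\Delta_\theta(\rho_k)\big)<2^{-k}.\]
\end{itemize}

Suppose that stage $k-1$ is complete. Choose $\eta\in(0,2^{-k})$ so small that
\[2\eta<\ell(\alpha_{k-1},\rho_{k-1})-a,\qquad\rho_{k-1}+\eta<\eps/2,\]
and that the $\eta$-neighborhood of $\alpha_{k-1}$ lies in the interior of $U_{k-1}$. Apply
Proposition~\ref{P:thin} to $\alpha_{k-1}$, $\rho_{k-1}$ and $\eta$. It gives $\alpha_k\in\cS$ in the
interior of $U_{k-1}$, and a radius $\rho'$, with
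\[\rho_{k-1}\leq\rho'<r(\alpha_k)<\eps/2,\qquad \ell(\alpha_k,\rho')>a,\qquad
\dist\big(c_{\alpha_k},\Delta_{\alpha_k}(\rho')\big)<2^{-k}.\]
By Lemma~\ref{L:radius}, we may choose $\rho_k\in[\rho',r(\alpha_k))$ with
$a<\ell(\alpha_k,\rho_k)<a+2^{-k}$. Enlarging the subdisk does not increase its distance to the
critical point. So (1) and (2) hold, and the two inequalities in (3) hold for $\theta=\alpha_k$.
By parts (c) and (a) of Lemma~\ref{L:limits}, they persist for all $\theta$ near $\alpha_k$ with
$r(\theta)\geq\rho_k$. We take $U_k$ short enough for this. The construction is complete.

Let $\alpha$ be the common point of the intervals $U_k$, and let $\rho_\infty=\lim\rho_k$. Then
$|\alpha-\beta|<\eps$ and $\rho_\infty\leq\eps/2$. For $j\geq k$ we have $r(\alpha_j)>\rho_k$.
By Lemma~\ref{L:limits}(a) and \eqref{E:closed}, it follows that $r(\alpha)\geq\rho_\infty$ and
$\alpha\in\HT_N$. In particular, (3) applies to $\theta=\alpha$ for every $k\geq1$.

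The second inequality in (3) shows that $c_\alpha$ lies in the closure of
$\Delta_\alpha(\rho_\infty)$. If $r(\alpha)$ were larger than $\rho_\infty$, this closure would be
contained in $\Delta_\alpha$, which contains no critical point. Hence
\[r(\alpha)=\rho_\infty<\eps\qquad\text{and}\qquad c_\alpha\in\partial\Delta_\alpha .\]
By Theorem~\ref{T:high-type}(c), $\alpha$ is a Herman number.

It remains to compute the area. Fix $k\geq1$. For $j\geq k$, (1) and (2) give
$\ell(\alpha_j,\rho_k)\geq\ell(\alpha_j,\rho_j)>a$. By Lemma~\ref{L:limits}(c) and the first
inequality in (3),
\[a\leq\ell(\alpha,\rho_k)<a+2^{-k}.\]
Since the radii $\rho_k$ tend to $r(\alpha)$, Equation~\eqref{E:J} shows that the sets
$L_\alpha(\rho_k)$ decrease to $J_\alpha$. Therefore $\area(J_\alpha)=a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:almost-all}]
We may assume that $\eps<1$. Fix $\beta\in\cS$, and note that $\area(K_\beta)>0$, as $K_\beta$
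contains a Siegel disk. Escaping to infinity is an open condition on $(\alpha,z)$. So by
\eqref{E:usc}, we have $\area(K_\alpha)<(1+\eps/2)\area(K_\beta)$ for all $\alpha$ near $\beta$.
By Theorem~\ref{T:main}, among these there is a Herman number $\alpha$ with
$\area(J_\alpha)=(1-\eps/2)\area(K_\beta)$. Then
\[\frac{\area(J_\alpha)}{\area(K_\alpha)}>\frac{1-\eps/2}{1+\eps/2}>1-\eps.\qedhere\]
\end{proof}

\subsection{Typical orbits}

\begin{proof}[Proof of Corollary~\ref{C:attractor}]
Take $\alpha$ from Theorem~\ref{T:main}, with $a>0$. By Theorem~\ref{T:high-type}(c) and
\eqref{E:pc-boundary}, $\pc_\alpha=\partial\Delta_\alpha$ is a Jordan curve. The boundary values of
$\varphi_\alpha$ conjugate an irrational rotation to $P_\alpha$ on this curve, and carry normalized
arc length to the harmonic measure viewed from $0$. So $P_\alpha$ is minimal on
$\partial\Delta_\alpha$, and the harmonic measure is its only invariant probability there.

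By a theorem of Lyubich \cite{Ly83}, the $\omega$-limit set of almost every $z\in J_\alpha$ is
contained in $\pc_\alpha$. By minimality, it is equal to $\partial\Delta_\alpha$. As in \cite{AC18},
every weak limit of the measures $\frac1n\sum_{k<n}\delta_{P_\alpha^k(z)}$ is then an invariant
probability on $\partial\Delta_\alpha$. These measures therefore converge to the harmonic measure.
\end{proof}

\end{document}
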